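# Complex Hyperbolic Structures on Disc Orbibundles. Seifert and Graph Manifolds at Infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Anan′in and Gusevskii found a complex hyperbolic structure on the trivial disc bundle over the surface of genus $2$. We determine all disc orbibundles with Euler number $e\ge0$ that carry a convex cocompact complex hyperbolic structure. The base may be any closed hyperbolic $2$-orbifold with cone points, orientable or not. We also show that every closed orientable Seifert manifold with hyperbolic base and $|e|<\frac12|\chi|$ bounds a complex hyperbolic disc orbibundle, and that the constant $\frac12$ is optimal. In particular, every closed orientable $\mathbb H^2\times\mathbb R$-manifold has a uniformizable spherical CR structure. Finally, a closed orientable prime $3$-manifold without hyperbolic pieces has a finite cover with such a structure exactly when it is neither Euclidean nor Sol.

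## 1. Introduction

Which closed $3$-manifolds appear at infinity of quotients of the complex hyperbolic plane? More generally, which have a *spherical CR structure*, that is, an atlas modelled on $(\mathrm{PU}(2,1),\mathbb S^3)$? Euclidean and Sol manifolds have none [Gol], [Min], while Seifert manifolds with orientable base and nonzero Euler number do (see [KT]). For the geometry $\mathbb H^2\times\mathbb R$, the question goes back to [Gol, p. 583]. Anan′in and Gusevskii [AGu] gave an example by constructing a complex hyperbolic structure on the trivial disc bundle over the surface of genus $2$. They asked if it has a holomorphic section.

Other complex hyperbolic disc bundles over orientable surfaces are constructed in [GKL] (see [Bot] for their Euler numbers), [AGG], and [Bro]. Botós and Grossi [BGr] found many orbibundles over spheres with three cone points, some of them with Euler number zero. Here we treat all bases.

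Let $O$ be a closed connected $2$-orbifold whose only singularities are cone points of orders $\alpha_1,\dots,\alpha_m$. We write $\chi$ for its Euler characteristic, assumed negative, and $\chi_0$ for that of the underlying surface. Let $M\to O$ be an orbibundle of closed discs with oriented total space. Near the $i$-th cone point, $M$ is the quotient of a bidisc by
$$(z,w)\mapsto(\zeta z,\zeta^{\beta_i}w),\qquad \zeta=\exp(2\pi i/\alpha_i),\qquad 0\le\beta_i<\alpha_i .$$
The Euler number $e$ is the self-intersection number of the zero section, and
$$b:=e-\sum_i\beta_i/\alpha_i$$
is an integer. The data $O,b,\beta_i$ determine $M$. We call $M$ *complex hyperbolic* if, as an oriented orbifold, it is diffeomorphic to $(\mathbb H^2_{\mathbb C}\cup\Omega)/\Gamma$, where $\Gamma\subset\mathrm{PU}(2,1)$ is discrete and $\Omega\subset\mathbb S^3$ is its domain of discontinuity. Thus $\Gamma$ is convex cocompact, as in [AGu]. Antiholomorphic isometries are not allowed, even when $O$ is nonorientable.

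**1.1. Theorem.** (a) *If $e>\chi/2$ and $b\le-\chi_0$, then $M$ is complex hyperbolic.*

(b) *If $e\ge0$ and $M$ is complex hyperbolic, then $b\le-\chi_0$ and the interior of $M$ is a Stein space.*

*So, an orbibundle with $e\ge0$ is complex hyperbolic if and only if $b\le-\chi_0$.*

The theorem of [AGu] is the case $m=0$, $e=0$, $\chi=-2$ with $O$ orientable. By (b), their bundle has no holomorphic section.

Every closed orientable Seifert manifold over $O$ is the boundary of an associated disc orbibundle, with $\gcd(\alpha_i,\beta_i)=1$. It has the geometry $\mathbb H^2\times\mathbb R$ exactly when $e=0$ [Sco]. A spherical CR structure of the form $\Omega/\Gamma$ is called *uniformizable*.

**1.2. Theorem.** *Let $Y$ be a closed orientable Seifert manifold with hyperbolic base and $|e|<\frac12|\chi|$. Then its disc orbibundle is complex hyperbolic for at least one of the two orientations. This is false with any larger constant in place of $\frac12$. In particular, every closed orientable $\mathbb H^2\times\mathbb R$-manifold has a uniformizable spherical CR structure.*

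**1.3. Theorem.** *Let $Y$ be a closed orientable prime $3$-manifold with no hyperbolic piece in its geometric decomposition. Some finite cover of $Y$ has a uniformizable spherical CR structure if and only if $Y$ is neither Euclidean nor Sol.*

We do not settle all negative Euler numbers. Theorem 1.1 leaves open the range $e\le\chi/2$ and, for $\chi/2<e<0$, the single family $\chi_0=2$, $b=-1$.

Our building block is fibred by complex geodesics, like the polyhedra of [AGG] and [AGu]. The fibration comes from a variation of Hodge structure. Over closed surfaces, these variations are among those described by Loftin and McIntosh [LMc]. The idea of obtaining geometric structures or discreteness from a nowhere vanishing component of a Higgs field appears for other groups in [CTT] and [Fil]; see also [LZ].

For a nonorientable base, we construct the block with cusps, open the cusps, and close them up with bundles over Möbius bands. Gluing along short geodesics follows the idea of [GKL]. Theorem 1.3 is the CR analog of a theorem of Kapovich on flat conformal structures (see [Kap]), and its proof uses plumbing as in [GLT].

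## 2. The Block and the Neck

This section reduces Theorem 1.1(a) to the existence of a block.

**2.1. Preliminaries.** Let $V$ be a hermitian space of signature $++-$. We write $\mathrm B\subset\mathbb PV$ for the ball of negative points, $\mathrm S$ for its boundary, and $\overline{\mathrm B}:=\mathrm B\cup\mathrm S$. Put $G:=\mathrm{PU}V$, with Lie algebra $\mathfrak g$. A *structure* on an oriented $4$-orbifold with boundary is an orientation-preserving atlas modelled on $(G,\overline{\mathrm B})$.

**2.1.1. Lemma.** *Let $M$ be a compact connected orbifold with a structure, finitely covered by a manifold. Then $M=(\mathrm B\cup\Omega)/\Gamma$ for a discrete group $\Gamma\subset G$ with domain of discontinuity $\Omega$.*

**Proof.** To prove that the interior is complete, we may assume that $M$ is a manifold. A Cauchy sequence in the interior accumulates at some $x\in M$. Take a chart $U$ at $x$ and a neighbourhood $U'\Subset U$ of $x$. The hyperbolic distance from $U'\cap\mathrm B$ to $\mathrm B\setminus U$ is positive. Hence the sequence eventually lies in $U$ and is Cauchy in $\mathrm B$. So $x$ is interior.

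Thus the developing map takes the interior of the universal cover isometrically onto $\mathrm B$. A local homeomorphism that is injective on a dense open set is injective. Therefore $M=(\mathrm B\cup\Omega')/\Gamma$ with $\Omega'\subset\Omega$. This set is compact and dense in $(\mathrm B\cup\Omega)/\Gamma$, so $\Omega'=\Omega$. ∎

We use the coordinates $\overline{\mathrm B}\setminus\{\infty\}=\{(z,w)\mid\operatorname{Im}w\ge|z|^2\}$ and define $A,D\in\mathfrak g$ by
$$\exp(tA)(z,w)=(z+t,\ w+2itz+it^2),\qquad\exp(tD)(z,w)=(e^tz,\ e^{2t}w).$$
Every nilpotent element of $\mathfrak g$ with nonzero square is conjugate to $A$. The flow of $D$ on $\overline{\mathrm B}\setminus\{0,\infty\}$ has the cross-section $|w|=1$. Writing $w=e^{i\psi}$, we identify its orbit space with the smooth convex body
$$Q:=\{(z,\psi)\in\mathbb C\times[0,\pi]\mid|z|^2\le\sin\psi\}.$$

A *half-ball* in a manifold with boundary is an embedded copy of $\{x\in\mathbb R^3\mid|x|\le1,\ x_3\ge0\}$ that meets the boundary transversally, exactly along its flat face. Its hemispherical face is its *lid*. By the disc theorem, two systems of $k$ disjoint half-balls in a $3$-manifold with connected boundary differ by a compactly supported ambient isotopy.

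**2.2. The Block.** Let $X\in\mathfrak g$ be conjugate to $A$ or to a nonzero multiple of $D$. Let $H\subset\overline{\mathrm B}$ be a half-ball that is transversal to $X$ and meets each orbit at most once. We call $(X,H)$ a *gate*, and consider gates up to the action of $G$. The *tube* of the gate is
$$\exp(\mathbb RX)H/\langle\exp X\rangle=(\mathbb R/\mathbb Z)\times H,$$
and its *wall* is the product of $\mathbb R/\mathbb Z$ with the lid. If $X$ is a multiple of $D$, the image of $H$ in $Q$ is a half-ball, the *shadow* of the gate.

Let $F$ be a compact oriented $2$-orbifold with cone points, possibly with boundary. A *block* over $F$ is a disc orbibundle with a $(G,\overline{\mathrm B})$-atlas such that:

- the boundary circles of the fibres go to $\mathrm S$;
- near each component of $\partial F$, the block is identified with a neighbourhood of the wall in the tube of some gate;
- the fibres over this component are the discs $\{t\}\times\text{lid}$, with $t$ following the orientation of $\partial F$.

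The flows trivialize the block over $\partial F$. The *Euler number* of the block is taken relative to this trivialization, with the total space oriented by the atlas.

We prove the following proposition in Sections 5 and 6.

**2.2.1. Proposition.** *Let $F$ be connected, with Euler characteristics $\chi<0$ and $\chi_0$ as above. Let $b$ and $0\le\beta_i<\alpha_i$ be integers such that $b\le-\chi_0$ and $e:=b+\sum\beta_i/\alpha_i>\chi/2$. Then there is a block over $F$ with the invariants $e,\beta_i$ and irreducible holonomy, all of whose gates have the form $(A,H)$.*

**2.3. Opening the Cusps.** Next we replace the parabolic gates by loxodromic ones with small shadows.

**2.3.1. Lemma.** *Under the conditions of Proposition 2.2.1, for every sufficiently large $\lambda$ there is a block over $F$ with the invariants $e,\beta_i$ whose gates have the form $(D/\lambda,H')$, with shadows in $\{\operatorname{Re}z>\frac12\}$.*

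**Proof.** Take the block of Proposition 2.2.1 and let $(A,H)$ be one of its gates. Put $A_\lambda:=A+D/\lambda$. As holomorphic vector fields, $A=\partial_z+2iz\partial_w$ and $D=z\partial_z+2w\partial_w$. It follows that $\exp(\lambda A)$ carries $A_\lambda$ to $D/\lambda$.

We check that $(A_\lambda,H)$ is a gate for large $\lambda$. Transversality is an open condition. Suppose that $\exp(tA_\lambda)h=h'$ with $h,h'\in H$ and $t\ne0$, along a sequence $\lambda\to\infty$. The first coordinates satisfy $z'+\lambda=e^{t/\lambda}(z+\lambda)$, so $t$ is bounded. Since $H$ meets each orbit of $A$ at most once, $t\to0$. This contradicts the uniform transversality of $A_\lambda$ to $H$.

On $H':=\exp(\lambda A)H$, we have $z=\lambda+O(1)$ and $w=i\lambda^2+O(\lambda)$. Hence the shadow of $(D/\lambda,H')$ tends to the point $(1,\pi/2)\in Q$.

Now we deform the holonomy. Take the standard presentation of the orbifold group $\pi_1F$. Vary the images of the handle generators freely, and those of the elliptic and peripheral generators by conjugation. The long relator defines a map to $G$. The image of its differential is the Killing orthogonal complement of the centralizer of the holonomy in $\mathfrak g$ [Wei]. By irreducibility, this map is a submersion. The implicit function theorem gives representations $\varrho_\lambda$, tending to the original one, in which each peripheral element $g\exp(A)g^{-1}$ is replaced by $g_\lambda\exp(A_\lambda)g_\lambda^{-1}$ with $g_\lambda\to g$.

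It remains to apply the Ehresmann–Thurston argument. The atlas of a block is a section of the flat $\overline{\mathrm B}$-bundle over it, transversal to the horizontal foliation and taking the boundary circles of the fibres to $\mathrm S$. The elliptic generators are only conjugated by elements tending to $1$. So we can identify the flat orbibundles of all $\varrho_\lambda$ in such a way that the foliations converge smoothly.

Near a wall, the formula $(t,h)\mapsto g_\lambda\exp(tA_\lambda)h$ defines a section that converges to the original one in $C^1$. Interpolate between the two sections in a fixed collar, along the geodesics of a fibre metric that is a product near $\mathrm S$. For large $\lambda$, the result is transversal and satisfies the same boundary condition. The orbibundle and its trivialization over $\partial F$ have not changed. ∎

**2.4. The Neck.** We close the walls in two ways.

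**2.4.1. Lemma.** *Let $X=D/\lambda$.*

(i) *Two walls with gates $(X,H_1)$ and $(-X,H_2)$ whose shadows are disjoint can be joined by a disc bundle over an annulus, compatibly with the orientations of the bases.*

(ii) *A wall with gate $(X,H)$ whose shadow lies in $\{\operatorname{Re}z>0\}$ can be closed by a disc bundle over a Möbius band.*

*In both cases, the atlas extends over the added bundle, and the added bundle has relative Euler number $0$.*

**Proof.** Put
$$R:=(\overline{\mathrm B}\setminus\{0,\infty\})/\langle\exp X\rangle=(\mathbb R/\mathbb Z)\times Q.$$
The tube of a gate is the part of $R$ over its shadow.

(i) Let the *neck* be the closure of the complement of the two tubes in $R$. Near a wall, the block is the inside of the tube and the neck is the outside. So their atlases fit together.

By the disc theorem, a circle-equivariant diffeomorphism of $R$ takes the tubes to $\{\pm\operatorname{Re}z\ge\frac12\}$. Compose it with a map $(t,q)\mapsto(t+\phi(q),q)$ that takes the fibres on the walls to the discs $t=\text{const}$. The neck becomes $\{|\operatorname{Re}z|\le\frac12\}$. The map $(t,\operatorname{Re}z)$ fibres it by discs over an annulus, extending the fibrations of the walls.

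The two sections given by $\operatorname{Im}z=0$ with $\psi=\pi/2$ and with $\psi=\pi/3$ are disjoint and flow-invariant. Hence the relative Euler number vanishes.

(ii) Let $\iota(z,w):=(-z,w)$. The holomorphic isometry $\gamma:=\iota\exp(X/2)$ has square $\exp X$ and acts freely on $R$ by
$$(t,z,\psi)\mapsto(t+\tfrac12,-z,\psi).$$
Remove from $R$ the tube of $(X,H)$ and its image under $\gamma$. These are disjoint. Make the normalization of (i) with compact support in $\{\operatorname{Re}z>0\}$, and extend it $\gamma$-equivariantly. The fibration and both sections are then $\gamma$-invariant. The quotient by $\gamma$ is the required bundle over a Möbius band. ∎

**Proof of Theorem 1.1(a).** If $O$ is orientable, apply Proposition 2.2.1 to $F=O$.

Otherwise, remove disjoint Möbius bands from $O$, away from the cone points, so that the remainder $F$ is orientable. Neither $\chi$ nor $\chi_0$ changes. Take the block over $F$ given by Lemma 2.3.1 and close its walls by Lemma 2.4.1(ii). We obtain a structure on an orbibundle over $O$ with the invariants $e,\beta_i$, that is, on $M$.

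In both cases, $O$ is finitely covered by a surface, and Lemma 2.1.1 applies. ∎

**2.4.2. Remark.** Let $O$ be a nonorientable surface and let $e=0$. The orientation cover of $O$ gives a complex hyperbolic trivial bundle. Its Toledo invariant $\tau$ vanishes, because the deck transformation is holomorphic and reverses the orientation of the base. So the relation $-3|\tau|=2(\chi+e)$, conjectured in [Bot], fails for this bundle.

## 3. Two Obstructions

In this section, we prove Theorem 1.1(b) and the optimality of the constant $\frac12$.

**3.1. Lemma.** *Let $M$ be complex hyperbolic. After an isotopy of the zero section, each cone point has a uniformizing chart with linearizing holomorphic coordinates $(z,w)$ in which the section is $\{w=0\}$. In this chart, the generator that rotates the base by $2\pi/\alpha_i$ acts as $\operatorname{diag}(\zeta,\zeta^{\beta_i})$ or as its complex conjugate.*

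**Proof.** Let $P$ be the tangent plane of the section at the fixed point, and let $J$ be the complex structure there. The orthogonal complex structures compatible with the orientation form a $2$-sphere. Exactly two of them, $\pm J_P$, make $P$ a complex line. The generator rotates this sphere and fixes both $J$ and $J_P$.

So either $J=\pm J_P$, or the generator acts trivially on the sphere. In the second case, it commutes with a subgroup $\mathrm{SU}(2)\subset\mathrm{SO}(4)$ that is transitive on the sphere, and we can rotate $P$ equivariantly to a $J$-complex line. It remains to straighten the section. The eigenvalues are determined by $\beta_i$ and the orientation. ∎

**Proof of Theorem 1.1(b).** Take a finite Galois cover $M'\to M$ that is a disc bundle over an orientable surface. Its boundary is strictly pseudoconvex. By Grauert's theorems [Gra], its interior is holomorphically convex, every compact complex curve in it has negative self-intersection, and it is Stein if it contains no such curve.

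The intersection form on $H_2(M')=\mathbb Z$ is nonnegative since $e\ge0$. So the interior of $M'$ is Stein. Hence the interior of $M$ is a normal Stein space with cyclic quotient singularities.

Passing to the orientation cover of $O$ doubles $b$ and $\chi_0$, so we may assume that $O$ is orientable. Let $\widehat M$ be the minimal resolution of the interior of $M$. Let $\Sigma\subset\widehat M$ be the proper transform of the section from Lemma 3.1. It is a smooth surface of Euler characteristic $\chi_0$. It meets a generic fibre once, so it is homologically nontrivial.

Near the point of $\Sigma$ over the $i$-th cone point, $z^{\alpha_i}$ and $wz^{-\beta_i}$ are coordinates on $\widehat M$. The local push-off $w=\varepsilon z^{\beta_i}$ contributes $\beta_i/\alpha_i$ to $e$, and it becomes disjoint from $\Sigma$ in $\widehat M$. Therefore $\Sigma\cdot\Sigma=b$.

The only compact curves in $\widehat M$ are those of the resolution, and none of them is a $(-1)$-curve. Moreover, $\Sigma$ lies in a compact strictly pseudoconvex domain of $\widehat M$. We use two known results.

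- The complex structure of a compact complex surface with nonempty strictly pseudoconvex boundary and no $(-1)$-curves can be deformed to a Stein structure [BdO].
- A homologically nontrivial, smoothly embedded, closed connected oriented surface $\Sigma$ in a Stein surface satisfies $\Sigma\cdot\Sigma+|c_1\cdot\Sigma|\le-\chi(\Sigma)$ ([LM]; see [GS, §11.4]).

Together, they give $b\le-\chi_0$. ∎

**3.2. Proposition.** *Let $k\ge2$ and $n:=4k+1$. Let $M$ be the orbibundle over the sphere with $b=-2$ and with the three pairs $(\alpha_i,\beta_i)$ equal to $(2,1)$, $(3,2)$, $(n,n-k)$. Then $M$ is not complex hyperbolic with either orientation, and $e/\chi\to\frac12$ as $k\to\infty$.*

**Proof.** We have $\chi=\frac1n-\frac16$ and $e=\frac16-\frac kn=\frac\chi2-\frac1{4n}$. With the opposite orientation, the Euler number is positive and $b=-1$. Theorem 1.1(b) excludes this case.

Suppose that $M$ is complex hyperbolic with the given orientation, and apply Lemma 3.1 to the three standard generators. The generator of order $2$ is the reflection
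$$R:v\mapsto v+2\langle v,x\rangle x,\qquad\langle x,x\rangle=-1,$$
in a point of $\mathrm B$. The generator of order $3$ has trace $0$. After an antiholomorphic conjugation if necessary, the generator of order $n$ is $U=\operatorname{diag}(1,\zeta,\zeta^{-k})$ in an orthonormal basis of signature $-++$. Here $\zeta=e^{2i\varphi}$ and $\varphi=\pi/n$.

The product of the three generators is $1$, so $\operatorname{tr}(RU)=\operatorname{tr}U+2\langle Ux,x\rangle=0$. For $x=(x_0,x_1,x_2)$, this reads
$$1=(1+2|x_1|^2)(1-\zeta)+(1+2|x_2|^2)(1-\zeta^{-k}).$$
Multiply by $e^{-i\varphi}$ and take real parts:
$$\cos\varphi=(1+2|x_2|^2)\big(\cos\varphi-\cos(2k+1)\varphi\big).$$
This is impossible because $\cos\varphi>0$ and $\frac\pi2<(2k+1)\varphi<\pi$. ∎

## 4. The Manifolds at Infinity

We now turn to the ideal boundary and prove Theorems 1.2 and 1.3.

**4.1. Seifert Manifolds.** When $\gcd(\alpha_i,\beta_i)=1$, all $\beta_i$ are positive. Reversing the orientation then replaces $e,\beta_i,b$ by $-e$, $\alpha_i-\beta_i$, $-b-m$.

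**Proof of Theorem 1.2.** Orient the orbibundle so that $e\le0$. If $m=0$, then $b=e\le0<-\chi_0$. If $m>0$, then $b<e$, so $b\le-1$. Thus Theorem 1.1(a) applies unless $\chi_0=2$ and $b=-1$. In that case $m\ge3$. The opposite orientation has $e\ge0$ and $b=1-m\le-2$, so Theorem 1.1(a) applies to it.

The constant is optimal by Proposition 3.2, where all three pairs are coprime. ∎

**4.1.1. Remark.** An $\mathbb H^2\times\mathbb R$-manifold $Y$ as in Theorem 1.2 has spherical CR structures inducing *each* orientation, though we do not claim that both are uniformizable. Indeed, Theorem 1.1(a) covers both orientations unless the underlying surface of the base is a sphere. In that case, take a positive $n\equiv-1$ modulo all $\alpha_i$. The subgroup $\mathbb Z/n$ of the circle acts freely on $Y$. The quotient has Euler number $0$ and the invariants $\alpha_i-\beta_i$, so it is $Y$ with the opposite orientation. We can therefore pull a structure back from one orientation to the other.

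**4.2. Graph Manifolds.** Consider a finite connected graph with a sign on each edge. To a vertex of valence $\nu\ge1$, assign a disc bundle with Euler number $e$ over a closed oriented surface of genus $g$. The boundary of the plumbing of these bundles is a *plumbed manifold*.

**4.2.1. Proposition.** *There is an absolute constant $g_0$ with the following property. If $g>|e|+4g_0\nu$ at every vertex, then the plumbed manifold is the ideal boundary of a convex cocompact complex hyperbolic manifold.*

**Proof.** We first construct auxiliary blocks that preserve a complex geodesic. Surfaces in this proof have curvature $-1$.

By residual finiteness, some closed hyperbolic surface has injectivity radius $>20$ at a point $x$. Remove two points at distance $>20$ from $x$. By the Schwarz lemma, the complete hyperbolic metric on the punctured surface still has injectivity radius $>20$ at $x$. Open the two cusps to geodesics of length $2/\lambda$ and glue them together. For every large $\lambda$, this gives a closed surface of a fixed genus $g_0$ with a nonseparating geodesic of length $2/\lambda$ and a point of injectivity radius $>19$. The disc of radius $3$ about that point and the collar of radius $3$ about the geodesic are embedded and disjoint.

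Lift the Fuchsian group to $\mathrm{SL}_2\mathbb R$ so that the short geodesic has positive trace. This is possible because the geodesic is nonseparating. Let $\mathrm{SL}_2\mathbb R$ act on $\overline{\mathrm B}$ by
$$(z,w)\mapsto\Big(\frac z{cw+d},\ \frac{aw+b}{cw+d}\Big).$$
The coordinate $w$ makes the quotient a disc bundle. Its square is the tangent bundle of the base, so its Euler number is $1-g_0$. The short geodesic has holonomy conjugate to $\exp(D/\lambda)$.

Pass to the $\nu$-fold cyclic cover dual to the short geodesic. Around one lift of the geodesic, remove the fibres over the collar $\frac15<\psi<\pi-\frac15$, whose radius is less than $3$. With either orientation of the base, the remainder is a block. We call it a *chain*. It has the following properties.

- Its base has Euler characteristic $-2\nu(g_0-1)$, and its Euler number is $-\nu(g_0-1)$.
- Its two gates have the form $(-D/\lambda,H)$, with shadows in $\{|z|<\frac12\}$. Here we use $\sin\frac15<\frac14$, and the isometry $(z,w)\mapsto(z/w,-1/w)$, which changes the sign of $D$.
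- It contains $\nu$ disjoint copies of the part $\{|z_1|\le\frac45\}$ of the unit ball $\{|z_1|^2+|z_2|^2\le1\}$, fibred by $z_1$.

Fix a vertex and put
$$g':=g-2-2\nu(g_0-1),\qquad e':=e+2\nu(g_0-1).$$
Then $|e'|<g'$. By Lemma 2.3.1, there are two blocks over surfaces with two boundary circles: one of genus $g'$ with Euler number $e'$, and one of genus $1$ with Euler number $0$. Use the same large $\lambda$ for all blocks.

By Lemma 2.4.1(i), we can join these two blocks in a cycle, alternating with two chains. Give the base of one chain its complex orientation, and the base of the other the opposite orientation. The result is a structure on the disc bundle of genus $g$ and Euler number $e$. It contains $\nu$ copies of $\{|z_1|\le\frac45\}$ with each orientation of the base.

For every edge, choose an unused copy at each end. Take equal orientations if the edge is positive, and opposite orientations if it is negative. Remove $\{|z_1|<\frac34\}$ from both copies, and interchange $z_1$ and $z_2$ in the second one. Then glue in the part
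$$\{|z_1|\le\tfrac34,\ |z_2|\le\tfrac34\}$$
of the closed unit ball. Its faces $|z_1|=\frac34$ and $|z_2|=\frac34$ are disjoint because $2\cdot\frac9{16}>1$. So the atlases fit together.

On the boundary, this operation removes a fibred solid torus at each end of the edge and joins the two boundary tori by $T^2\times[0,1]$, interchanging fibre and meridian. Hence the boundary is the plumbed manifold. Lemma 2.1.1 completes the proof. ∎

**Proof of Theorem 1.3.** A closed spherical CR $3$-manifold with amenable holonomy is finitely covered by $\mathbb S^3$, by $\mathbb S^2\times\mathbb S^1$, or by a Heisenberg nilmanifold [Min]. This excludes Euclidean and Sol manifolds and their finite covers.

Manifolds with the geometries $\mathbb S^3$, $\mathbb S^2\times\mathbb R$, and Nil have finite covers uniformized by the trivial group, a cyclic loxodromic group, and a Heisenberg lattice, respectively. A manifold with the geometry $\mathbb H^2\times\mathbb R$ or $\widetilde{\mathrm{SL}}_2\mathbb R$ is finitely covered by a circle bundle over an orientable surface of genus $\ge2$. After a fibrewise cover and a choice of orientation, its Euler number is $0$ or $1$. Theorem 1.1(a) applies.

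There remains the case of a nongeometric graph manifold. By [KL, Lemma 2.1], it has a finite orientable cover in which every Seifert piece is $F\times\mathbb S^1$, with $F$ orientable of genus $\ge2$, and the fibres of adjacent pieces have intersection number $\pm1$. This cover is a plumbed manifold.

Let $n$ be odd. For each $F$, assign an $n$-cycle to each of its $\nu$ boundary circles. The product of these cycles is an even permutation, hence a commutator in the symmetric group. So $F$ has a connected cover $F'$ of degree $n$ in which every boundary circle has a connected preimage.

Multiply $F'\to F$ by the $n$-fold cover of $\mathbb S^1$. On each boundary torus, we obtain the cover corresponding to $n\mathbb Z^2\subset\mathbb Z^2$. These covers glue together by the original gluing matrices. We obtain a plumbed manifold with the same graph, signs, and Euler numbers. Its genera $g'$ satisfy
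$$2g'-2+\nu=n(2g-2+\nu).$$
For large $n$, Proposition 4.2.1 applies. ∎

## 5. Existence of the Block: Hodge Theory

Here we construct the family of complex geodesics that fibres the block.

Let $W_x\subset V$ be a smooth family of planes of signature $+-$, parametrized by a surface. Its derivative along a real tangent vector is a linear map $W_x\to V/W_x$. We call the family *transversal* if, for every nonzero tangent vector, all nonzero vectors in the kernel of this map are positive. This condition is open in the $1$-jet of the family.

**5.1. Lemma.** *For a transversal family, the projection of the disc bundle $\{(x,p)\mid p\in\mathbb PW_x\cap\overline{\mathrm B}\}$ to $\overline{\mathrm B}$ is a local diffeomorphism. If $L_x\subset W_x$ is a family of positive lines, this bundle is the unit disc bundle of $\operatorname{Hom}(W/L,L)$.*

**Proof.** Consider the projection of the whole projective bundle $\mathbb PW$ to $\mathbb PV$. It is an immersion on each fibre. A nonzero vector in the kernel of its differential at $(x,p)$ therefore gives a nonzero tangent vector at $x$ whose derivative map kills $p$. This is impossible for $p\in\overline{\mathrm B}$.

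The nonpositive lines in $W_x$ are the graphs of the maps $W_x\cap L_x^\perp\to L_x$ of norm at most $1$. This gives the second assertion. ∎

We use the following case of Simpson's correspondence [Sim]. Its statement at the punctures includes the nilpotent orbit theorem ([Sch]; see [SS] for complex variations).

**5.2. Theorem.** *Let $\Sigma$ be a compact Riemann surface, let $P\subset\Sigma$ be finite, and put $K:=\Omega^1_\Sigma(\log P)$. Let $E=E^2\oplus E^1\oplus E^0$ be a sum of line bundles, with holomorphic maps $\theta:E^k\to E^{k-1}\otimes K$. Suppose that $\deg E=0$ and that every proper nonzero $\theta$-invariant subbundle has negative degree.*

*Then $(E,\theta)$ is the graded object of a holomorphic flag $L\subset W\subset\mathcal V$ on $\Sigma$, where $\mathcal V$ has a logarithmic connection $\nabla$ with $\nabla L\subset W\otimes K$. The residues are nilpotent and the monodromy is irreducible. Over $\Sigma\setminus P$, there is a parallel hermitian form with signatures $+$, $+-$, $++-$ on $L$, $W$, $\mathcal V$. These data are unique up to isomorphism and rescaling of the form.*

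Let $F,b,\beta_i$ be as in Proposition 2.2.1. Identify the interior of $F$ with $\widehat F\setminus P$, where $\widehat F$ is a compact Riemann orbifold with cone points $x_i$, and $P$ is a finite set of ordinary points. The orbibundle $K:=\Omega^1(\log P)$ has degree $-\chi$.

Since $b\le-\chi_0$, we can choose an effective divisor $\Delta_0$ of degree $-\chi_0-b$, disjoint from $P$ and from the cone points. Put
$$\Delta:=\Delta_0+\sum_i\frac{\alpha_i-1-\beta_i}{\alpha_i}\,x_i,\qquad N:=K(-\Delta).$$
Then $\deg N=e$. In a uniformizing coordinate $z$ at $x_i$, the bundle $N$ is generated by $s=z^{\alpha_i-1-\beta_i}dz$, and $z^{\beta_i}s$ is invariant. So $N$ has the local invariants $\beta_i$. Define
$$E^2:=N,\qquad E^1:=\mathcal O,\qquad E^0:=K^{-1}.$$
Let $\theta$ consist of the inclusion $N\to K$ and the identity $\mathcal O\to K^{-1}\otimes K$.

**5.3. Lemma.** *On $\widehat F$, there is a $\mathbb P^2$-orbibundle with a logarithmic connection and a flag $\mathbb PL\subset\mathbb PW$ which is locally the projectivization of data as in Theorem 5.2, with graded object $(E,\theta)$ up to a line bundle twist. Its holonomy is an irreducible representation in $G$. The family $W$ is transversal over $\widehat F\setminus P$, and $\operatorname{Hom}(W/L,L)=N$.*

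**Proof.** Take a finite Galois orbifold cover of $\widehat F\setminus P$ by a surface, and let $\Sigma$ be its compactification. Passing to a further cover, we can assume that the pullback of $E$ has degree divisible by $3$. The pullback of $K$ is the logarithmic canonical bundle of $\Sigma$.

The only proper nonzero $\theta$-invariant subbundles are $E^0$ and $E^1\oplus E^0$. Their slopes are smaller than that of $E$ exactly when
$$\chi<\frac{e+\chi}3\qquad\text{and}\qquad\frac\chi2<\frac{e+\chi}3 .$$
Both inequalities follow from $e>\chi/2$. Twist $E$ on $\Sigma$ by a line bundle to make its degree zero, and apply Theorem 5.2.

A deck transformation changes the twisted bundle by a line bundle of degree zero, which is unitary flat. By uniqueness, the deck transformation lifts to the projectivized data and induces the given action on $\mathbb PE$. By irreducibility, the lift is unique. So these lifts form an action of the deck group.

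The stabilizer of a point over $P$ acts trivially on the fibre of $\mathbb PE$. Hence it acts unipotently on the fibre of $\mathbb P\mathcal V$. Being finite, it acts trivially there. Thus the projectivized data descend to $\widehat F$, with nilpotent residues.

The derivative of $W$ vanishes on $L$ and induces the isomorphism $\theta:E^1\to E^0\otimes K$. Its kernel along any nonzero real tangent vector is therefore the positive line $L$. Finally, $\operatorname{Hom}(W/L,L)=\operatorname{Hom}(E^1,E^2)=N$. ∎

By Lemma 5.1, the disc bundle of $N$ over $\widehat F\setminus P$ acquires a $(G,\overline{\mathrm B})$-atlas. The developing map is the restriction of a holomorphic map on $\mathbb PW$, so it preserves the orientation. This proves Proposition 2.2.1 when $F$ is closed.

## 6. Existence of the Block: The Cusps

It remains to make the fibration flow-invariant near each point of $P$ and to find the gates.

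Take a local coordinate $q=e^{2\pi i\xi}$ at a point of $P$, and write $\xi=x+iy$. A logarithmic connection with nilpotent residue is locally gauge equivalent to one with a constant coefficient. Hence, in a flat frame, the flag is
$$(L,W)=\exp(\xi X)\Phi(q),$$
where $X\in\mathfrak g$ is nilpotent and $\Phi$ is holomorphic at $q=0$.

Both components of $\theta$ are isomorphisms at $P$. So $\Phi(0)=(\mathbb Cv,\ \mathbb Cv+\mathbb CXv)$ with $X^2v\ne0$, and we may assume that $X=A$. The condition $A^2v\ne0$ means that $v$ is a point of the affine $(z,w)$-plane, say $v=(a,\ c+ia^2)$. Thus $\exp(\xi A)\Phi(0)$ consists of the point $z=\xi+a$ on the parabola $w=c+iz^2$ and the tangent line at that point.

Let $\kappa:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. We replace the flag by
$$\exp(\xi A)\,\Phi\big(\kappa(y-y_0)q\big).\tag{1}$$
It is unchanged for $y\le y_0$ and is invariant under the flow of $A$ for $y\ge y_0+1$.

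**6.1. Lemma.** *For large $y_0$, the lines $L$ in* (1) *are positive, and the planes $W$ have signature $+-$ and form a transversal family.*

**Proof.** Fix a point $x+iy$ with $y\ge y_0$. Apply the isometry $\delta\exp(-xA)$, where $\delta:=\exp(-(\log y)D)$, and use the variable $\xi':=(\xi-x)/y$. The family (1) becomes $\exp(\xi'A)\,\delta\,\Phi(\kappa q)$.

The matrices $\delta^{\pm1}$ have norm $O(y)$, while $|q|=e^{-2\pi y}$. As $y\to\infty$, the flag $\delta\Phi(0)$ tends to the flag formed by the origin and the line $w=0$. So, as $y_0\to\infty$, the $1$-jet of the family at $\xi'=i$ converges uniformly to that of the family of tangent flags of the parabola $w=iz^2$ at the point $(i,-i)$.

This point is positive, and its tangent line contains $(0,i)\in\mathrm B$. The derivative of the family of tangent lines to a conic vanishes only at the point of tangency. So the limit has all the required properties, and they are open conditions. ∎

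For $y\ge y_0+1$, let $C_y\subset\overline{\mathrm B}$ be the fibre over $\xi=iy$.

**6.2. Lemma.** *For large $y_0$ and $y_1:=y_0+2$, there is a gate $(A,H)$ with lid $C_{y_1}$. The fibres $C_y$ with $y$ slightly less than $y_1$ lie in its tube.*

**Proof.** The functions $\omega:=w-iz^2$ and $\eta:=\operatorname{Im}z$ identify the orbit space of $A$ in $\overline{\mathrm B}\setminus\{\infty\}$ with $\{\operatorname{Im}\omega\ge2\eta^2\}$. This is diffeomorphic to a closed half-space.

Put $z_0:=iy+a$ and $\mu:=\operatorname{Im}z_0$. On $C_y$, we have $\omega=c-i(z-z_0)^2$. Writing $z-z_0=u+i(\eta-\mu)$, we see that $C_y$ is the disc
$$u^2+(\eta+\mu)^2\le2\mu^2+\operatorname{Im}c .$$
For large $y$, it follows that $|\eta-\mu|\ge\mu/2$ on $C_y$. The pair $(\omega,\eta)$ determines $(z-z_0)^2$ and the nonzero number $\operatorname{Im}(z-z_0)$, so it determines $z$. By Lemmas 5.1 and 6.1, $C_y$ is transversal to the flow.

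Hence $C_y$ projects to a properly embedded disc in the half-space. By Alexander's theorem, this disc is the lid of a half-ball. For $y=y_1$, lift the half-ball to $\overline{\mathrm B}$, extending the given lift of its lid. This is $H$.

By transversality, the projected discs move with nonzero normal velocity as $y$ grows. They leave every compact set because $|\omega-c|\ge\mu^2/4$. So they move outwards, which proves the last assertion. ∎

Cut each cusp at $y=y_1$. By Lemmas 5.1, 6.1, and 6.2, we obtain a block over $F$ with irreducible holonomy and the local invariants $\beta_i$. The orientation of $\partial F$ requires the generator $-A$, which $\iota$ conjugates to $A$.

The map $\Phi(\kappa q)$ is homotopic to $\Phi(q)$ and is constant near $q=0$. Therefore the modified bundle $\operatorname{Hom}(W/L,L)$ extends over $\widehat F$ as a bundle isomorphic to $N$, and the trivialization given by the flow extends over the removed discs. So the Euler number of the block is $\deg N=e$. This proves Proposition 2.2.1. ∎
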